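\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\title{Exceptional points on the modular curves $X_0^*(N)$\\ with square-free levels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{teo}{Theorem}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lema}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\New}{\operatorname{New}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
\maketitle

\begin{abstract}
\noindent Let $N$ be a square-free integer. Elkies conjectured that, for large
$N$, every rational point of $X_0^*(N)$ is a cusp or a CM point. We prove that,
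among the levels with at most $r$ prime factors, all of them $\leq y$, at most
$(2^ry)^c$ carry any other rational point, where $c$ is absolute. Under a
recently announced bound for prime isogeny degrees, this leaves only $x^{o(1)}$
such levels up to $x$. The proof rests on a form of Vojta's inequality for
$X_0(N)$ which needs no gap between the heights of the two points. We also bound,
with at most one exception, the height of the points of degree
$\leq N^{1/2-\varepsilon}$ on $X_0^*(N)$ with non-isogenous conjugates.
\end{abstract}

\section{Introduction}

Let $N$ be a square-free integer, and let $X_0^*(N)$ be the quotient of $X_0(N)$
by its group of Atkin--Lehner involutions. A point of this curve is called
\emph{exceptional} if it is neither a cusp nor a CM point. In \cite{El}, Elkies
showed that every $\Q$-curve without CM is isogenous to one that comes from an
exceptional rational point of some $X_0^*(N)$, and he conjectured that such points
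exist for only finitely many $N$. See \cite{AHS} for the known examples.

For a given level, finiteness is well understood. Faltings' theorem applies to the
rational points when the genus is at least two, and Bars and Gonz\'alez \cite{BG}
found the levels with infinitely many quadratic points. Much less is known when
$N$ varies. Every factor of the jacobian has odd analytic rank, so Mazur's method
is not available. For prime levels, Dogra and Le Fourn \cite{DL} proved that the
quadratic Chabauty set is finite, and Parent \cite{Par} studied the height of the
quadratic points of $X_0(p)$ that do not come from $X_0^*(p)(\Q)$.

Recently, \c{T}urca\c{s} \cite{Tu} deduced from the Bombieri--Lang conjecture that
the prime isogeny degrees of non-CM curves over fields of degree $d$ are bounded
in terms of $d$. As reported in \cite[\S1.4]{Tu}, Alp\"oge has announced a proof
of that conjecture, and also a bound $O(d^4)$ for these primes. These statements
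do not bound the number $r$ of prime factors of $N$, because a rational point of
$X_0^*(N)$ gives an elliptic curve over a field of degree up to $2^r$. The
announced bound says that the prime factors are $O(16^r)$, and this still allows
about $16^{r^2}$ levels for each $r$.

Here we deal with this remaining range. Two points are \emph{isogenous} if their
elliptic curves are isogenous over $\Qb$. We say that $P\in X_0^*(N)(\Qb)$ is
\emph{separated} if it is exceptional and its distinct Galois conjugates are
pairwise non-isogenous. Every exceptional rational point is separated. Our main
theorem is unconditional.

\begin{teo}\label{main}
There is an effective absolute constant $c$ with the following property. Let
$d,r\geq1$ and $y\geq2$. Among the square-free integers $N$ with at most $r$ prime
factors, all of them $\leq y$, there are at most
$$(2^r\,d\,y)^{c}$$
for which $X_0^*(N)$ has a separated point of degree $\leq d$.
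\end{teo}

\begin{cor}\label{sparse}
Assume that there is a constant $A$ such that $p\leq Ad^A$ whenever a non-CM
elliptic curve over a field of degree $d$ has a rational isogeny of prime degree
$p$. Then at most $e^{O_A(r)}$ square-free levels with $r$ prime factors carry an
exceptional rational point. The number of all such levels up to $x$ is at most
$x^{O_A(1/\log\log x)}$.
\end{cor}

The hypothesis of the corollary is the announced bound, and it is used nowhere
else. We do not prove Elkies' conjecture. Our method shows that two exceptional
points repel each other, and it cannot exclude a single one.

There are two classical repulsion principles on a curve of genus $g$. Mumford's
\cite{Mu} concerns points of comparable heights, and bounds the cosine of their
N\'eron--Tate angle from above only. Vojta's \cite{Vo1,Vo2} bounds it by about
$g^{-1/2}$, provided that one height is much larger than the other. On $X_0(N)$ we
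obtain almost Vojta's bound, on both sides and for any ratio of the heights. Let
$H(x)$ be the absolute logarithmic Weil height of $j(x)$, and embed $X_0(N)$ in
its jacobian by means of a cusp.

\begin{teo}\label{angle}
There is an effective absolute constant $c$ such that, if $N$ is square-free,
$X_0(N)$ has genus $g\geq2$, and $x,y\in Y_0(N)(\Qb)$ are non-isogenous with
$H(x),H(y)\geq N^c$, then
$$|\la x,y\ra|\leq c\,\sqrt{\frac{\log N}{g}}\;|x|\,|y|\,.$$
\end{teo}

The degrees of $x$ and $y$ are arbitrary. The geometric fact behind this theorem
is that, for correspondences which are not modular, the genus in the
Castelnuovo--Weil inequality can be replaced with a logarithm.

\begin{prop}\label{cw}
Let $N$ be as in Theorem \ref{angle} and let $\ell$ be the least prime not
dividing $N$. Let $C\subset X_0(N)\times X_0(N)$ be an irreducible curve of
bidegree $(a,b)$, with $ab>0$, and let $T_C$ be the induced endomorphism of the
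jacobian. Unless $C$ is a Hecke curve of degree less than
$[\mathrm{SL}_2(\mathbb{Z}):\Gamma_0(N)]$, one has
$$\tr(T_CT_C^\dagger)\leq40(\ell+1)\,ab\,.$$
\end{prop}

For nef classes on the square of a general curve, see \cite{FM}. Several ideas in
our proofs come from earlier work. Commutation with a Hecke operator was played
against the gonality in the study of automorphisms \cite{KM,BH}, and Clozel and
Ullmo \cite{CU} characterized modular correspondences through invariant measures.
The use of adjunction is taken from \cite{Vo1}. Yuan's inequality \cite{Yu} is
also the source of small sections in the quantitative Vojta inequality of
\cite{YYZ}. The final comparison of heights with ranks follows Demjanenko and
Manin \cite{Ma}.

For a single level, the same argument applies to the quadratic points considered
in \cite{BG}, and to points of much larger degree. For a non-cuspidal point $P$ of
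$X_0^*(N)$, let $H(P)$ be the least value of $H$ at a point of $X_0(N)$ above $P$.

\begin{teo}\label{low}
There is an effective absolute constant $c$ such that, for $\varepsilon>0$ and
square-free $N\geq N_0(\varepsilon)$, the separated points $P\in X_0^*(N)(\Qb)$ of
degree $\leq N^{1/2-\varepsilon}$ satisfy $H(P)\leq N^c$, with at most one
exception up to isogeny and Galois conjugation.
\end{teo}

\section{Preliminary results}

In Sections 2--4, $N$ is square-free, $X=X_0(N)$ has genus $g\geq2$, and $J$ is
its jacobian. We write $B(N)=\{w_m: m\mid N\}$ for the Atkin--Lehner group,
$\omega(N)$ for the number of prime factors of $N$, and $\psi=\psi(N)$ for the
degree of $j\colon X\to\mathbb{P}^1$. Implied constants are effective, and they
are absolute unless a subscript is shown. With $\ell$ as above, we put
$$\kappa=\sqrt{40(\ell+1)}\ll\sqrt{\log N}\,.$$
The genus formula gives $2g-2\leq\psi/6$, and the complex gonality of $X$ is at
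least $7\psi/800$ by \cite{Ab}.

Since $J$ is semistable, all its endomorphisms are defined over $\Q$ (cf.\
\cite{Ri}). By the Eichler--Shimura congruence, $T_\ell$ is therefore central in
$\cE=\End(J)\otimes\R$. We endow $\cE$ with the inner product
$(S,T)=\tr(ST^\dagger)$, where $\dagger$ is the Rosati involution and the trace is
taken on $H^1(X,\R)$. Thus $\|1\|^2=2g$.

We denote by $\la\ ,\ \ra$ and $|\ |$ the N\'eron--Tate pairing and norm on
$J(\Qb)\otimes\R$ attached to twice the theta divisor, and we identify $x\in X$
with $x-\infty$. All cusps are zero in this space, by the Manin--Drinfeld theorem.
The function $h=H/\psi$ is a height of degree one on $X$. Sums over the places $v$
of a number field $K$ carry the weights $[K_v:\Q_v]/[K:\Q]$.

We use adelic $\Q$-line bundles, written additively. \emph{Nef} means a uniform
limit of nef hermitian models. We need the following three results.

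\begin{itemize}
\item[(A)] (Hodge index theorem \cite{YZ}.) An integrable adelic divisor
$\overline D$ of degree zero on a curve satisfies $\overline D^2\leq-|D|^2$.
\item[(B)] (Zhang \cite[Theorem 1.10]{Zh}.) If $\overline G$ is nef of positive
degree on a curve, and infinitely many algebraic points have height $\leq e$, then
$\overline G^2\leq2e\deg G$.
\item[(C)] (Yuan \cite[Theorem 2.2]{Yu}, passed to uniform limits.) Let
$\overline A,\overline R$ be nef on a projective surface over $\Q$, with $A,R$
ample, and let $\overline L=\overline A-\overline R$. Let $\chi(n\overline L)$ be
the logarithm of the volume of the unit ball of the sup norm on $H^0(nL)_\R$,
relative to the lattice of sections of norm $\leq1$ at all finite places. Then
$$\chi(n\overline L)\geq\bigl(\overline A^3-3\,\overline A^2\overline R\bigr)\,n^3/6+o(n^3)\,.$$
\end{itemize}

\begin{lema}\label{discs}
Let $x\in X(K)$ with $j(x)\neq0,1728,\infty$. There are radii
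$\rho_v(x)\in(0,1]$, almost all equal to $1$, such that $j$ maps a neighbourhood
$U_v(x)$ of $x$ isomorphically onto the disc $|j-j(x)|_v<\rho_v(x)$, and
$$\sum_v\log(1/\rho_v(x))\leq N^{O(1)}(1+h(x))\,.$$
For archimedean $v$, the isomorphism extends to the disc of radius $2\rho_v(x)$.
\end{lema}

\noindent{\bf Proof.} The map $j$ is finite \'etale over the open disc with centre
$j(x)$ and radius $R_v=\min(1,|j(x)|_v,|j(x)-1728|_v)$, and
$\sum_v\log(1/R_v)\leq2H(x)+O(1)$. For archimedean $v$ this covering splits, and
we take $\rho_v=R_v/2$. Over a $p$-adic field, a finite \'etale covering of degree
$\psi$ of an open disc of radius $R$ splits geometrically if $p>\psi$, and in any
case it splits over the concentric disc of radius $|p|^{2\psi}R$ (cf.\ \cite{DR}).
We choose $\rho_v$ accordingly. The primes $p\leq\psi$ add
$2\psi\sum_{p\leq\psi}\log p$ to the sum. \hfill$\Box$

\begin{lema}\label{small}
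If $j(x)$ is a root of unity, then $|x|^2\leq N^{O(1)}$.
\end{lema}

\noindent{\bf Proof.} Let $j(z)=2$. We shrink the radii of Lemma \ref{discs} for
$x$ and $z$ until they are at most $|j(x)-2|_v$, or half of this for archimedean
$v$. This costs $O(1)$, and makes $U_v(x)$ and $U_v(z)$ disjoint. Give the divisor
$x$ the Green function equal to $\log(\rho_v(x)/|j-j(x)|_v)$ on $U_v(x)$ and to
$0$ elsewhere, and do the same for $z$. Then $x-z$ has self-intersection
$\sum_v\log(\rho_v(x)\rho_v(z))$, so $|x-z|^2\leq N^{O(1)}$ by (A). The fibre
$j^{-1}(2)$ is linearly equivalent to a cuspidal divisor. Hence $x$ is the average
of the $\psi$ vectors $x-z$. \hfill$\Box$

\medskip
Let $\New_M^*$ be the set of weight two newforms of level $M$ fixed by $B(M)$, and
set
$$\cF_N=\{f\in\New_M^*\ :\ M\mid N,\ L'(f,1)\neq0\}\,.$$
The jacobian of $X_0^*(N)$ is isogenous to the product of the varieties $A_f$, one
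for each Galois orbit in $\bigcup_{M|N}\New_M^*$. For $f\in\cF_N$, let $e_f\in\cE$
be the projector onto the $B(N)$-invariant part of the $f$-eigenspace. The $e_f$
are symmetric and pairwise orthogonal, and $\|e_f\|^2=\tr e_f=2$. By \cite{GZ,KL},
the rank of $A_f(\Q)$ equals $\dim A_f$. Therefore
\begin{equation}\label{rank}
\dim_\R e_f\bigl(J(\Q)\otimes\R\bigr)=1\qquad\text{for all }f\in\cF_N\,.
\end{equation}
The next lemma is proved in the Appendix.

\begin{lema}\label{many}
For $\varepsilon>0$ and square-free $N\geq N_0(\varepsilon)$, one has
$\#\cF_N\geq N^{1-\varepsilon}$.
\end{lema}

\section{Geometric case}

Let $F_1$ and $F_2$ be the classes of the fibres of the projections
$p_1,p_2\colon X\times X\to X$. For $T\in\cE$, let $\cP(T)$ be the pull-back of
the Poincar\'e class by $(x,y)\mapsto(x,Ty)$, with the sign for which the
associated height is $\la x,Ty\ra$. Then $\cP(T)\cdot F_i=0$ and
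$\cP(S)\cdot\cP(T)=-(S,T)$.

Let $C$ be an irreducible curve on which $p_1$ and $p_2$ have degrees $a,b>0$. It
acts on divisors by $C(y)=p_{1*}p_2^*(y)$, and
\begin{equation}\label{class}
C\equiv bF_1+aF_2-\cP(T_C)\,,\qquad C^2=2ab-\|T_C\|^2\,.
\end{equation}

A \emph{Hecke curve} is the closure of the image of $\tau\mapsto(\tau,\gamma\tau)$,
with $\gamma\in\mathrm{GL}_2^+(\Q)$. It has $a=b$, and we call it \emph{small} if
$a<\psi$. If $\gamma$ is primitive integral of determinant $n$, then
$a\psi\geq\psi(n)$. So there are finitely many small Hecke curves. A pair of
non-cuspidal points lies on a Hecke curve if, and only if, the points are
isogenous, and this curve is unique when they have no CM.

\begin{lema}\label{rigid}
If $2(\ell+1)b$ is less than the gonality of $X$, then $C$ is a Hecke curve.
\end{lema}

\noindent{\bf Proof.} Since $T_C$ commutes with $T_\ell$, for any two points
$y,y_0$ we have
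$$C(T_\ell y)+T_\ell C(y_0)\sim T_\ell C(y)+C(T_\ell y_0)\,.$$
Both sides are effective of degree $2(\ell+1)b$, so they are equal. Thus the
divisor $C(T_\ell y)-T_\ell C(y)$ does not depend on $y$. For general $y$ its
support avoids any given finite set, so it is zero. Hence
$C\circ T_\ell=T_\ell\circ C$ as correspondences. The transpose of $C$ has the
same property.

The rest is a case of \cite{CU}, and we include a proof. Let $\mu$ be the
hyperbolic probability measure on $X$. For a non-cuspidal point $y$, the measures
$(\ell+1)^{-k}T_\ell^k(y)$ tend to $\mu$ (cf.\ \cite{COU}). Choosing $y$ such that
$C(y)$ contains no cusp, we get $C(\mu)=b\mu$.

Near a general point of the first factor, $C$ is the union of the graphs of $a$
conformal maps $\phi_i$. Let $\varrho\,|dz|^2$ be the hyperbolic metric and let
$\varrho_i|dz|^2$ be its pull-back by $\phi_i$. Then $\sum\varrho_i=b\varrho$,
$\Delta\log\varrho=2\varrho$ and $\Delta\log\varrho_i=2\varrho_i$. The convexity
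of $\log\sum e^{u_i}$ and the Cauchy--Schwarz inequality give
$$2\varrho=\Delta\log\sum\varrho_i\ \geq\ \frac{2\sum\varrho_i^2}{\sum\varrho_i}
\ \geq\ \frac2a\sum\varrho_i=\frac{2b}{a}\,\varrho\,.$$
So $a\geq b$, and transposing gives $a=b$. Equality then forces
$\varrho_i=\varrho$ for all $i$. Hence $\phi_1$ lifts to some
$\gamma\in\mathrm{PSL}_2(\R)$ and, by analytic continuation, $C$ contains the
image of the graph of $\gamma$. As $a$ and $b$ are finite, $\gamma$ commensurates
$\Gamma_0(N)$. Therefore $\gamma\in\mathrm{PGL}_2^+(\Q)$. \hfill$\Box$

\medskip
\noindent{\bf Proof of Proposition \ref{cw}.} By adjunction and the
Riemann--Hurwitz formula,
$$C^2+(2g-2)(a+b)=2p_a(C)-2\geq(2g-2)\,b\,.$$
With (\ref{class}), this gives $\|T_C\|^2\leq2ab+\psi a/6$. If $C$ is not a small
Hecke curve, then $b\geq7\psi/(1600(\ell+1))$ by Lemma \ref{rigid}. Hence
$\psi a/6\leq39(\ell+1)ab$, and $\|T_C\|^2\leq\kappa^2ab$. \hfill$\Box$

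\medskip
It follows that only the small Hecke curves can prevent a Vojta divisor from being
nef.

\begin{lema}\label{decomp}
Let $t\geq1$ be rational, and let $T\in\End(J)\otimes\Q$ with $\|T\|\leq1$. Then
$$(\kappa+1)(t^{-1}F_1+tF_2)-\cP(T)\equiv L'+Z\,,$$
where $L'$ is nef and $Z$ is an effective $\Q$-divisor supported on small Hecke
curves.
\end{lema}

\noindent{\bf Proof.} Write $a_C$ for the degree of a Hecke curve $C$. The
conditions $(S,T_C)\leq a_Ct$, for all small $C$, define a rational polyhedron in
$\cE$ which contains $0$. Let $S$ be its nearest point to $T$. Then
$T-S=\sum m_CT_C$ with rational $m_C\geq0$, and $m_C=0$ unless $(S,T_C)=a_Ct$.
Setting $m=\sum m_Ca_C$, we obtain
$$1\geq\|T\|^2=\|S\|^2+2tm+\|T-S\|^2\,,$$
so $\|S\|\leq1$ and $m\leq1/t$. Take $Z=\sum m_CC$. By (\ref{class}),
$$L'\equiv\bigl[\kappa(t^{-1}F_1+tF_2)-\cP(S)\bigr]+(t^{-1}-m)F_1+(t-m)F_2\,.$$
The class in brackets is positive on fibres. On any other irreducible curve $C$,
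its degree is $\kappa(a/t+bt)-(S,T_C)$. For a small Hecke curve this is
nonnegative by the choice of $S$. Otherwise it is at least
$2\kappa\sqrt{ab}-\|T_C\|\geq0$, by Proposition \ref{cw}. \hfill$\Box$

\section{Arithmetic case}

We now turn Lemma \ref{decomp} into an inequality of heights. The error must be
polynomial in $N$ and linear in $t$.

Let $\overline F=\psi^{-1}j^*\mathcal{O}(1)$, with the metrics whose height is
$h$. For $T\in\End(J)\otimes\Q$, let $\overline{\cP}(T)$ carry the canonical
metrics, and let $\overline\theta(T)$ be its restriction to the diagonal. The
latter has degree $\tr T$ and height $\la x,Tx\ra$. A subscript $i$ denotes
pull-back by $p_i$. In this section, $x$ and $y$ are points of $X(\Qb)$ with
$j$-invariants different from $0,1728,\infty$.

\begin{lema}\label{key}
Let $t\geq1$ and $\alpha$ be rational, with $|\alpha|\leq N^2$, and let
$S,T\in\End(J)\otimes\Q$ have norm $\leq1$. Set
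$$\overline B=\alpha\overline F+\overline\theta(S)\,,\qquad
\overline L_0=t^{-1}\overline B_1+t\overline B_2-\overline{\cP}(T)\,.$$
Assume that $L_0\equiv L'+Z$, where $L'$ is nef and $Z$ is an effective
$\Q$-divisor which does not contain $(x,y)$. Then
$$h_{\overline L_0}(x,y)+2\bigl(t^{-1}h(x)+t\,h(y)\bigr)\geq-tN^{O(1)}\,.$$
\end{lema}

\noindent{\bf Proof.} Put $\overline G=\overline F+\overline\theta(1)$ and
$$\overline L=\overline L_0+t^{-1}\overline F_1+t\overline F_2\,,\qquad
\overline R=2N^2\bigl(t^{-1}\overline G_1+t\overline G_2\bigr)\,.$$
Each of $\overline R\pm\overline L$ is a positive combination of $\overline F_1$
and $\overline F_2$, plus the pull-back of a symmetric nef bundle on $J\times J$
with its canonical metrics. So both are nef, with ample underlying bundles. Below,
$n$ is large and sufficiently divisible.

\smallskip
\emph{Step 1: most sections are small.} Lemma \ref{small} and (B) give
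$\overline G^2\leq N^{O(1)}$. Since $\overline G_i^{\,3}=0$,
$$\overline R^3=24N^6(t+t^{-1})\deg G\cdot\overline G^2\leq tN^{O(1)}\,.$$
For $\overline A=\overline R+\overline L$ we have $\overline A^3\geq0$. We also
have $\overline A^2\overline R\leq4\overline R^3$, because
$2\overline R-\overline A$ is nef. By (C),
$\chi(n\overline L)\geq-n^3tN^{O(1)}$. Moreover $k=h^0(nL)\leq n^2N^{O(1)}$, since
the volume of $L$ is at most $R^2$, which does not depend on $t$.

By Minkowski's second theorem, $H^0(nL)$ has a basis $s_1,\dots,s_k$ with norms
$\leq1$ at the finite places and sup norms $e^{n\lambda_i}$ at infinity, such that
$\sum\lambda_i\leq n^2tN^{O(1)}$.

The points whose two $j$-invariants are roots of unity are Zariski dense. At these
points $h_{\overline L}\leq h_{\overline R}\leq\beta$, where $\beta=tN^{O(1)}$, by
Lemma \ref{small}. Evaluating $s_i$ at one of them where it does not vanish, we
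get $\lambda_i\geq-\beta$. Thus
\begin{equation}\label{markov}
\lambda_i+\beta\geq0\,,\qquad\sum_{i=1}^k(\lambda_i+\beta)\leq n^2tN^{O(1)}\,.
\end{equation}

\emph{Step 2: many sections have small index.} By Lemma \ref{discs}, there is a
rational number $\delta\in(0,1)$ with $\delta^{-1}\leq N^{O(1)}$ and
$$\delta\sum_v\log(1/\rho_v(u))\leq1+h(u)\qquad\text{for }u=x,y\,.$$
Let $Y\subset X\times X$ be the product of the divisors $(n\delta/t)\,x$ and
$(n\delta t)\,y$. It has length $n^2\delta^2$. The four classes
$$L-Z-\epsilon_1\delta t^{-1}(x\times X)-\epsilon_2\delta t\,(X\times y)\,,
\qquad\epsilon_1,\epsilon_2\in\{0,1\}\,,$$
are ample. By Serre vanishing and the Koszul resolution of $\mathcal{O}_Y$, the
sections of $nL-nZ$ over $\Qb$ surject onto its sections on $Y$. As $Z$ misses
$Y$, the same holds for $nL$. So at least $n^2\delta^2$ of the $s_i$ are nonzero
on $Y$. By (\ref{markov}), one of these, say $s$, has sup norm $e^{n\lambda}$ with
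$\lambda\leq tN^{O(1)}$.

\smallskip
\emph{Step 3: the product formula.} Expand $s$ at $(x,y)$ in the parameters
$j-j(x)$ and $j-j(y)$. There is a nonzero coefficient $s_{\mu\nu}$ with
$\mu<n\delta/t$ and $\nu<n\delta t$, and we take $(\mu,\nu)$ minimal for the
product order. Then $s_{\mu\nu}$ is a well-defined element of the fibre of $nL$ at
$(x,y)$. We bound it by Cauchy's inequality on $U_v=U_v(x)\times U_v(y)$.

Let $v$ be finite. An open disc in $X$ avoids the skeleton. So, after a finite
extension, it lies in the residue disc of a smooth point of the minimal semistable
regular model. The smooth locus maps to the N\'eron model, where the canonical
metrics come from cubical models (cf.\ \cite{MB}). Also, $\max(1,|j|_v)$ is
constant on each of our discs. Hence $nL$ has a frame of constant norm on $U_v$.

Let $v$ be archimedean. Lift the Abel--Jacobi map on $U_v(x)$ to a map $z$ into
the Lie algebra of $J$, translated so that $z(x)=0$. A holomorphic differential of
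norm one on $X$ has $L^2$-norm $\leq1$ on the doubled disc, so its integrals
inside $U_v(x)$ are $O(1)$. Thus $z$ has Hodge norm $O(1)$, and similarly for $y$.
On the universal covering, a canonical metric has a frame whose logarithmic norm
is a fixed multiple of its Riemann form. Besides, $\log\max(1,|j|)$ varies by
$O(1)$ on each disc. Hence $nL$ has a frame whose logarithmic norm varies by at
most $ntN^{O(1)}$ on $U_v$.

Summing Cauchy's inequalities over all places, we obtain
\begin{align*}
-n\,h_{\overline L}(x,y)&=\sum_v\log\|s_{\mu\nu}\|_v\\
&\leq n\lambda+\mu\sum_v\log\frac1{\rho_v(x)}+\nu\sum_v\log\frac1{\rho_v(y)}+ntN^{O(1)}\\
&\leq n\bigl(t^{-1}h(x)+t\,h(y)\bigr)+ntN^{O(1)}\,.
\end{align*}
Since $h_{\overline L}(x,y)=h_{\overline L_0}(x,y)+t^{-1}h(x)+t\,h(y)$, the lemma
follows. \hfill$\Box$

\begin{prop}\label{heights}
There is an absolute constant $c_1$ such that, with $\tilde h=h+N^{c_1}$, the
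following inequalities hold for all $T\in\cE$.
\begin{itemize}
\item[{\rm(i)}] $|\la x,Tx\ra-\tr(T)\,h(x)|\leq2\,\|T\|\,\tilde h(x)$.
\item[{\rm(ii)}] If $(x,y)$ lies on no small Hecke curve, then
$$|\la x,Ty\ra|\leq2(\kappa+3)\,\|T\|\,\sqrt{\tilde h(x)\,\tilde h(y)}\,.$$
\end{itemize}
\end{prop}

\noindent{\bf Proof.} By continuity and homogeneity, it is enough to treat
rational $T$ with $\|T\|\leq1$, with $1$ in place of $\|T\|$ on the right.

For (i), apply Lemma \ref{key} at $(x,x)$ with $t=1$, with
$\overline B=\pm(\overline\theta(T)-\tr(T)\overline F)$, and with no Poincar\'e
term. In this case $L_0\equiv0$.

For (ii), we may assume $h(x)\geq h(y)$, after exchanging the points and replacing
$T$ with $T^\dagger$. Apply Lemmas \ref{decomp} and \ref{key} to $\pm T$, with
$S=0$ and $\alpha=\kappa+1$. For every rational $t\geq1$, we get
$$|\la x,Ty\ra|\leq(\kappa+3)\bigl(t^{-1}\tilde h(x)+t\,\tilde h(y)\bigr)\,.$$
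Now let $t$ tend to $(\tilde h(x)/\tilde h(y))^{1/2}$. \hfill$\Box$

\medskip
\noindent{\bf Proof of Theorem \ref{angle}.} For $g<32$, use the Cauchy--Schwarz
inequality. Otherwise, take $T=1$ and choose $c$ so that $\tilde h\leq2h$ at both
points. Part (i) gives $|x|^2\geq g\,h(x)$ and $|y|^2\geq g\,h(y)$. Part (ii)
gives $|\la x,y\ra|\ll\kappa\sqrt{g\,h(x)h(y)}$. \hfill$\Box$

\section{Points of low degree}

Theorems \ref{main} and \ref{low} both follow from the next statement, which
compares points of two levels on a common divisor $M$.

\begin{prop}\label{repel}
There is an absolute constant $c_2$ with the following property. Let
$\varepsilon>0$ and $M\geq M_0(\varepsilon)$. Let $N$ and $N'$ be square-free
multiples of $M$ with $\omega(N/M),\omega(N'/M)\leq r$. Let $P\in X_0^*(N)$ and
$P'\in X_0^*(N')$ be separated points, of degrees $d$ and $d'$, such that
$$36^r\max(d,d')\leq M^{1/2-\varepsilon}\,,\qquad H(P)\geq M^{c_2}\log N\,,\qquad
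H(P')\geq M^{c_2}\log N'\,.$$
Then $P'$ is isogenous to a Galois conjugate of $P$, and $N=N'$.
\end{prop}

\noindent{\bf Proof.} In this proof $J$, $h$, $\kappa$ and $e_f$ refer to the
level $M$, and $\cF=\cF_M$. For $u,v\in J(\Qb)\otimes\R$, put
$$\Phi(u,v)=\bigl(\la u,e_fv\ra\bigr)_{f\in\cF}\in\R^{\cF}\,.$$
Error terms in $\R^\cF$ refer to the Euclidean norm.

\smallskip
\emph{Step 1: rational divisors.} Let $x\in X_0(N)$ lie above $P$, and let
$G_P\subset\operatorname{Gal}(\Qb/\Q)$ be the stabilizer of $P$, with coset
representatives $\sigma_1,\dots,\sigma_d$. Since $x$ has no CM, for each
$\sigma\in G_P$ there is a unique $m(\sigma)\mid N$ with
$\sigma x=w_{m(\sigma)}x$. Let $\pi\colon X_0(N)\to X_0(M)$ be the forgetful map.
For a character $\chi$ of $B(N)$ which is trivial on the $w_m$ with $m\mid M$, set
$$D_\chi=\sum_{i=1}^d\ \sum_{m\mid N/M}\chi(w_m)\,\pi(w_m\sigma_ix)\,.$$
For $m\mid M$ we have $\pi w_m=w_m\pi$ and $e_fw_m=e_f$. So, if
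$\chi(w_{m(\sigma)})=1$ for all $\sigma\in G_P$, then $e_fD_\chi$ lies in
$J(\Q)\otimes\R$.

Put $h_0=H(x)/\psi(M)$. An isogeny of degree $n$ changes $H$ by at most
$10+12\log n$ (cf.\ \cite[Theorem 1.1]{Paz}). Hence, if $c_2$ is large, every
point $u$ occurring in $D_\chi$ satisfies $h(u)=h_0(1+O(M^{-1}))$ and
$\tilde h(u)\ll h_0$.

\smallskip
\emph{Step 2: their heights.} Let $u=\pi(w_m\sigma_ix)$ and
$v=\pi(w_{m'}\sigma_{i'}x)$. We apply Proposition \ref{heights} to the operators
$T=\sum c_fe_f$ with $\sum c_f^2=1$, for which $\|T\|=\sqrt2$.

If $i\neq i'$, the two points are not isogenous, and
$\Phi(u,v)=O(\kappa h_0)$. If $i=i'$, put $n=mm'/\gcd(m,m')^2$. We claim that
\begin{equation}\label{pair}
\Phi(u,v)=2h_0\Bigl(\frac{a_n(f)}{\psi(n)}\Bigr)_{f\in\cF}+O(\kappa h_0)\,.
\end{equation}
The only Hecke curve through $(u,v)$ is the one defining $T_n$. It has degree
$\psi(n)$, and $(e_f,T_n)=2a_n(f)$.

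If $\psi(n)\geq\psi(M)$, this curve is not small. Then both $\Phi(u,v)$ and the
main term are $O(\kappa h_0)$, by Propositions \ref{heights}(ii) and \ref{cw}.

If $\psi(n)<\psi(M)$, write $(u,v)=(\pi_1z,\pi_2z)$, where $z\in X_0(Mn)$ and
$\pi_1,\pi_2$ are the two degeneracy maps. Then $\la u,Tv\ra=\la z,T'z\ra$, with
$T'=\pi_1^*T\pi_{2*}$. We have $\tr T'=(T,T_n)$ and $\|T'\|=\psi(n)\|T\|$, and the
height of degree one of $z$ is $h(u)/\psi(n)$. Proposition \ref{heights}(i) at the
level $Mn\leq M^3$ gives
$$\la u,Tv\ra=(T,T_n)\,h(u)/\psi(n)+O(h_0)\,.$$
Since $\#\cF\leq M^2$, replacing $h(u)$ with $h_0$ costs $O(h_0)$. This proves
(\ref{pair}).

Summing over all pairs, we obtain
\begin{equation}\label{gram}
\Phi(D_\chi,D_{\chi'})=2dh_0\,\delta_{\chi,\chi'}
\Bigl(\prod_{q\mid N/M}2\Bigl(1+\frac{\chi(w_q)a_q(f)}{q+1}\Bigr)\Bigr)_{f\in\cF}
+O(\kappa\,4^rd^2h_0)\,,
\end{equation}
where $q$ runs over primes. As $|a_q(f)|\leq2\sqrt q$, each factor of the product
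is at least $2(1-2\sqrt2/3)>1/9$. It follows that
\begin{equation}\label{lower}
|e_fD_\chi|^2\geq9^{-r}dh_0\quad\text{for all but }
O(\kappa^236^{2r}d^2)\text{ forms }f\in\cF\,.
\end{equation}
We define $D'_\chi$ and $h_0'$ from $P'$ in the same way.

\smallskip
\emph{Step 3: the points are isogenous.} Suppose that $P'$ is isogenous to no
conjugate of $P$. By Proposition \ref{heights}(ii),
\begin{equation}\label{cross}
\Phi(D_1,D_1')=O\bigl(\kappa\,4^rdd'\sqrt{h_0h_0'}\bigr)\,.
\end{equation}
By (\ref{rank}), the vectors $e_fD_1$ and $e_fD_1'$ are proportional. So, outside
the exceptions in (\ref{lower}),
$$\la D_1,e_fD_1'\ra^2=|e_fD_1|^2\,|e_fD_1'|^2\geq81^{-r}dd'h_0h_0'\,.$$
By (\ref{cross}), this can hold for only $O(\kappa^236^{2r}dd')$ forms. Altogether,
$$\#\cF\ll\kappa^236^{2r}\max(d,d')^2\ll M^{1-2\varepsilon}\log M\,,$$
which contradicts Lemma \ref{many} for $M\geq M_0(\varepsilon)$.

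\smallskip
\emph{Step 4: the levels agree.} Suppose that a prime $q\mid N/M$ divides no
$m(\sigma)$. Let $\chi(w_m)$ be $-1$ if $q\mid m$, and $1$ otherwise. Then
$e_fD_1$ and $e_fD_\chi$ are both rational, and
$\Phi(D_1,D_\chi)=O(\kappa4^rd^2h_0)$ by (\ref{gram}). The count of Step 3, with
$D_\chi$ in place of $D_1'$, gives the same contradiction. Hence $N$ is the least
common multiple of $M$ and all the $m(\sigma)$.

Let $E$ be the elliptic curve attached to $x$. Since $P$ is separated, $G_P$ is
the stabilizer of the isogeny class of $E$. Moreover, $m(\sigma)$ is the
square-free part of the degree of any isogeny $E\to\sigma E$, and this does not
change when $E$ is replaced with an isogenous curve. So $N$ depends only on $M$
and on the Galois orbit of the isogeny class of $E$. The same holds for $N'$, and
Step 3 gives $N=N'$. \hfill$\Box$

\medskip
Theorem \ref{low} is the case $M=N=N'$ and $r=0$.

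\medskip
\noindent{\bf Proof of Theorem \ref{main}.} Set
$M_1=\max\bigl(M_0(1/6),(36^rd)^3\bigr)$, and let $c_3$ be a large absolute
constant. Let $N\geq(M_1y)^{c_3}$ be a level as in the statement, with a separated
point $P$ of degree $\leq d$. Multiplying the prime factors of $N$ one at a time,
we find a divisor $M$ of $N$ with $M_1\leq M<M_1y$.

Any point $x$ above $P$ gives two non-CM elliptic curves, over a field of degree
$D\leq2^rd$, such that the least degree of an isogeny between them is $N$. The
isogeny estimate \cite[Th\'eor\`eme 1.4]{GR} gives
$$N\ll D^2\bigl(1+H(x)+\log D\bigr)^2\,.$$
Thus $H(P)\geq N^{1/3}\geq M^{c_2}\log N$, if $c_3$ is large enough. Since
$36^rd\leq M^{1/3}$, Proposition \ref{repel} with $\varepsilon=1/6$ shows that $M$
determines $N$. The number of levels is therefore at most $(M_1y)^{c_3}+M_1y$,
which is bounded by $(2^rdy)^c$. \hfill$\Box$

\medskip
\noindent{\bf Proof of Corollary \ref{sparse}.} If $\omega(N)\leq r$, an
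exceptional rational point gives a non-CM elliptic curve with a rational cyclic
$N$-isogeny over a field of degree $\leq2^r$. So Theorem \ref{main} applies with
$d=1$ and $y=\max(2,A\,2^{Ar})$. For $N\leq x$, one has
$\omega(N)\ll\log x/\log\log x$. \hfill$\Box$

\section{Appendix}

We prove Lemma \ref{many} by a first moment computation, similar to the one in
\cite{DL} for prime levels. Let $\Gamma^*\subset\mathrm{SL}_2(\R)$ be generated by
$\Gamma_0(N)$ and the Atkin--Lehner matrices. For $\varphi\in S_2(\Gamma^*)$, let
$\|\varphi\|^2$ be the integral of $|\varphi|^2dx\,dy$ over a fundamental domain.
The forms
$$f^*(\tau)=\sum_{e\mid N/M}e\,f(e\tau)\,,\qquad f\in\New_M^*\,,\quad M\mid N\,,$$
are an orthogonal basis of this space. The Petersson square of $f$ on
$\Gamma_0(M)$ is $\gg_\varepsilon M^{1-\varepsilon}$ by \cite{HL}. Hence
\begin{equation}\label{norm}
\|f^*\|^2=2^{-\omega(N)}\|f\|_{\Gamma_0(M)}^2\prod_{p\mid N/M}2\bigl(p+1+a_p(f)\bigr)
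\gg_\varepsilon N^{1-\varepsilon}\,.
\end{equation}

Put $y_0=N^{-1/2}$ and $E_1(u)=\int_u^\infty e^{-s}\,ds/s$. For
$\varphi=\sum a_ne^{2\pi in\tau}$, define
$$\Lambda(\varphi)=\int_{y_0}^\infty\varphi(iy)\log(y/y_0)\,dy
=\sum_{n\geq1}\frac{a_n}{2\pi n}\,E_1(2\pi ny_0)\,.$$
By invariance under $w_N$, this is half of the same integral over $(0,\infty)$.
Since $L(f,1)=0$, we get $\Lambda(f^*)=2^{\omega(N/M)}L'(f,1)/(4\pi)$. So
$\Lambda(f^*)\neq0$ exactly when $f\in\cF_N$.

The positive lower left entries in $\Gamma^*$ are the numbers $q\sqrt e$ with
$e\mid N$, $(N/e)\mid q$ and $\gcd(e,q)=1$. They are at least $\sqrt N$, so the
strip $0\leq x<1$, $y>y_0$ embeds in the quotient. Parseval's identity gives
$\sum|a_n|^2e^{-4\pi ny_0}/(4\pi n)\leq\|\varphi\|^2$. Using
$E_1(u)\leq e^{-u}\log(1+1/u)$ and the Cauchy--Schwarz inequality, we find that
the norm of the linear form $\Lambda$ satisfies
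\begin{equation}\label{lambda}
\|\Lambda\|^2\ll\sum_{n\geq1}\frac1n\log^2\bigl(1+\sqrt N/n\bigr)\ll\log^3N\,.
\end{equation}

Let $\varphi_0=\sum_ff^*/\|f^*\|^2$. The Petersson formula for $\Gamma_0(N)$ at
the pairs of cusps $(\infty,w_e\infty)$ (cf.\ \cite{DI}), summed over $e\mid N$,
reads
$$\frac{a_n(\varphi_0)}{4\pi\sqrt n}=\delta_{n,1}-2\pi\sum_{e,q}
\frac{S(\bar e,n;q)}{q\sqrt e}\,J_1\Bigl(\frac{4\pi\sqrt n}{q\sqrt e}\Bigr)\,,$$
with $e$ and $q$ as above. By Weil's bound and $|J_1(u)|\leq u/2$, each $e$
contributes $O(\sqrt n/N)$ to the sum. Hence
$a_n(\varphi_0)=4\pi\delta_{n,1}+O(2^{\omega(N)}n/N)$, and
$$\Lambda(\varphi_0)=2E_1(2\pi y_0)+O\bigl(2^{\omega(N)}N^{-1/2}\bigr)=\log N+O(1)\,.$$
On the other hand, (\ref{norm}) and (\ref{lambda}) give
$$\Lambda(\varphi_0)^2=\Bigl(\sum_{f\in\cF_N}\frac{\Lambda(f^*)}{\|f^*\|^2}\Bigr)^2
\leq\|\Lambda\|^2\sum_{f\in\cF_N}\frac1{\|f^*\|^2}
\ll_\varepsilon\#\cF_N\,N^{\varepsilon-1}\log^3N\,.$$
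As $\varepsilon$ is arbitrary, the lemma follows. \hfill$\Box$

\end{document}
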